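\documentclass[10pt]{article}
\usepackage{times,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\bf Proof: }}{~$\Box$\medbreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dg}{^\circ}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Optimal Angle Hexahedral Mesh Generation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every smooth three-dimensional domain has hexahedral meshes in which all face and dihedral angles lie between $72\dg-\eps$ and $120\dg+\eps$, and the scaled Jacobian is everywhere at least $\sqrt3/2-\eps$. None of these three constants can be improved. We also show that every polyhedron, however sharp its features, has a hexahedral mesh with face angles at most $120\dg+\eps$, which is again optimal, and dihedral angles less than $127\dg$. The complexity of this mesh is linear in that of any tetrahedralization of bounded aspect ratio.
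\end{abstract}

\section{Introduction}

Hexahedral meshes are widely used in finite element computation, and a large literature is devoted to producing them; see \cite{Pie} for a survey. A mesh is useful only if its elements are well shaped, and shape is usually judged by the angles of the elements or by their scaled Jacobian. The theory of the subject, however, has mostly been topological. Thurston~\cite{Thu} and Mitchell~\cite{Mit} determined which quadrilateral meshes of a sphere bound a topological hexahedral mesh, Eppstein~\cite{Epp} showed that linearly many cells suffice, and Erickson~\cite{Eri} extended these results to arbitrary topology. Eppstein ended his paper by asking whether hexahedral meshes admit quality guarantees like those known for quadrilaterals.

In the plane the guarantees are sharp. Bern and Eppstein~\cite{BE} proved that every polygon has a quadrilateral mesh with no angle above $120\dg$, and that no smaller bound is possible. Bishop~\cite{Bis} showed that for simple polygons all new angles can also be kept at least $60\dg$. In three dimensions, the only general bounds we know of come from cutting each element of a well-shaped tetrahedral mesh~\cite{LS,MV} into four hexahedra. For polyhedra these bounds deteriorate with the sharpest feature of the input, and even a regular tetrahedron yields a scaled Jacobian of only $1/\sqrt2$. Heuristic methods report minimum scaled Jacobians somewhat above $0.5$ on their test inputs~\cite{Tong}, without a guarantee.

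In this paper we answer Eppstein's question by showing that the constant $120\dg$ persists in three dimensions. First, for smooth domains of any topology, we find the best possible worst-case bounds on the largest angle, the smallest angle, and the scaled Jacobian. They are $120\dg$, $72\dg$, and $\sqrt3/2\approx0.866$, and a single mesh comes within $\eps$ of all three. Second, we mesh any polyhedron with face angles at most $120\dg+\eps$ and dihedral angles below $127\dg$, using $O(t)$ hexahedra if the polyhedron has a bounded aspect ratio tetrahedralization of size~$t$. Both results rest on one principle: a curvilinear coordinate system can be made almost orthogonal by small, rapid corrugations. The connectivity of a mesh can therefore be designed with almost no regard for the geometry of the domain.

These are existence theorems, and we do not propose the constructions for practical use. We give no explicit bound on the constants governing the number of elements or their aspect ratio, and we expect both to be very large. We also subdivide the boundary of the domain, and our elements are the usual trilinear ones, whose faces need not be flat. What the theorems provide is the limit against which practical methods can be measured.

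\section{Statement of the problem}

A trilinear map $H:[0,1]^3\to\R^3$ is determined by the images of the eight corners. It is {\em valid} if its Jacobian determinant is positive on the closed cube. A {\em hexahedral mesh} is a finite cell complex embedded in $\R^3$, whose three-dimensional cells are images of valid trilinear maps and meet face to face. Zhang~\cite{Zha} proved that a trilinear map is valid whenever its Jacobian is positive on the boundary of the cube. In particular every convex cuboid is valid, since along a flat convex face two of the partial derivatives span the face and the third points inwards.

At each corner of a cell, the three edges span a cone with three {\em face angles} and three {\em dihedral angles}. These are the angles of the mesh. For a matrix $A$ with independent columns $a_1,\dots,a_d\in\R^3$, where $d$ is $2$ or $3$, let
$$J(A)=\frac{|a_1\wedge\dots\wedge a_d|}{|a_1|\cdots|a_d|}.$$
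This is at most the sine of the angle between any two columns. The {\em scaled Jacobian} of a mesh is the minimum of $J(DH)$ over all points of all cells, not only their corners.

A {\em polyhedron} is a compact piecewise linear $3$-manifold in $\R^3$, and a mesh must fill it exactly. A {\em smooth domain} $\Omega$ is a compact smooth $3$-manifold in $\R^3$, and can in general only be approximated. An {\em $\eps$-approximation} of $\Omega$ is a mesh with edges shorter than $\eps$ and boundary vertices on $\partial\Omega$, such that nearest-point projection maps its boundary homeomorphically onto $\partial\Omega$ and changes normals by less than~$\eps$.

Throughout, $\delta$ is a small parameter and the constants in $O(\delta)$ are absolute. Two figures are {\em $\delta$-close} if they differ by an affine map whose linear part is within $\delta$ of an isometry; their angles then differ by $O(\delta)$. We also use the following elementary {\em distortion bound}: a linear map between planes, with singular values in ratio $\lambda\le1$, multiplies the tangent of half of any angle by a factor between $\lambda$ and $1/\lambda$. Finally, a standard degree argument lets us check our meshes one cell at a time.

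\begin{lemma}\label{degree}
Let $X$ be a compact oriented $d$-manifold divided into cubes, and let $H:X\to\R^d$ be continuous, and multilinear with positive Jacobian on each cube. Suppose $H$ maps $\partial X$ homeomorphically onto the boundary of a compact region $K$, with winding number one inside $K$ and zero outside. Then $H$ is a homeomorphism onto $K$.
\end{lemma}

\begin{proof}
All preimages of a generic point count positively, so such a point has one preimage if it is in $K$ and none otherwise. The map is finite-to-one and has positive local degree at each interior point of $X$, so it is open on the interior. Hence interior points map to the interior of $K$. Two of them with the same image would give an open set of doubly covered points.
\end{proof}

\section{Bern and Eppstein}

We first recall the planar result that we wish to extend. Bern and Eppstein~\cite{BE} pack a polygon with circles, use the packing to cut it into kites, and cut each kite into two triangles and each triangle into three quadrilaterals.

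\begin{theorem}[Bern, Eppstein]\label{planar}
Every polygon with $n$ vertices has a mesh of $O(n)$ quadrilaterals with no angle above $120\dg$. If all angles of a simple polygon are at least $120\dg$, every quadrilateral mesh of it has an angle of at least $120\dg$.
\end{theorem}

We will borrow their last step, in the following form. Given a triangle with all angles less than $120\dg$, let $M_1,M_2,M_3$ be the midpoints of its sides, and let $c$ be the Fermat point of $M_1M_2M_3$. The segments $cM_i$ meet at $120\dg$ angles and cut the triangle into three quadrilaterals. We call this the {\em Y-split}. The line $M_1c$ bisects the angle $M_2cM_3$, so it crosses $M_2M_3$, and hence the parallel side through $M_1$, at an angle between $60\dg$ and $120\dg$. Thus the three quadrilaterals are convex, with no angle above $120\dg$.

Two new difficulties appear in three dimensions.
\begin{itemize}
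\item Interior edges of degree other than four can meet one another, and their junctions may be worse than the edges themselves. At the center of a tetrahedron cut into four hexahedra, the scaled Jacobian is $4/(3\sqrt3)\approx0.77$ even in the most symmetric position. Zhang et al.~\cite{ZCFM} showed how to pull such junctions apart locally by inserting sheets of cells. Cooper and Thurston~\cite{CT} proved that every closed orientable $3$-manifold has a topological mesh whose irregular edges form disjoint curves of degrees three and five. We will need similar meshes for domains with boundary.
\item Orthogonal coordinates are scarce. In the plane they are supplied by conformal maps. In space the only conformal maps are M\"obius transformations, and by Dupin's theorem an orthogonal coordinate system that follows the boundary must also follow its lines of curvature.
\end{itemize}
We begin by showing that the second difficulty disappears once any error at all is allowed.

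\section{Nearly orthogonal coordinates}

Let $C_k$ consist of $k$ quadrants glued cyclically around a common apex; we use only $3\le k\le6$. A {\em grid manifold} $X$ of dimension $d$ is a compact space glued from unit squares or cubes, locally modeled on $C_k$ or a quadrant if $d=2$, and on $C_k\times[0,\infty)$ or an octant if $d=3$. Points corresponding to an apex with $k\ne4$ form the {\em singular set} $\Gamma$, and have {\em degree}~$k$. For $d=3$ this set consists of disjoint closed curves and arcs ending on the boundary.

We make $X$ a smooth manifold with corners by using the cube coordinates away from $\Gamma$, and the {\em conformal chart} $(\zeta,z)\mapsto(\zeta^{4/k},z)$ near $\Gamma$. Here $\zeta$ is the complex coordinate on $C_k$, and $z$ is omitted if $d=2$. We call the maximal smooth pieces of $\partial X$ its {\em walls}. For $d=3$ each wall is itself a grid manifold.

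A smooth embedding $F:X\to\R^3$ is {\em $\delta$-orthogonal} if, off $\Gamma$, its partial derivatives in the cube coordinates make angles within $\delta$ of $90\dg$. As one goes around $\Gamma$, the coordinate directions rotate in the conformal chart through at least a right angle. Therefore $F$ is $O(\delta)$-orthogonal near a point of $\Gamma$ if and only if its derivative there is, to within $O(\delta)$, conformal on the cross-section and takes the axis to the normal of that cross-section.

The next lemma is proved by corrugation, as in the work of Nash~\cite{Nash} and Gromov~\cite{Gro}; the formula we use is Theilli\`ere's~\cite{The}. Each corrugation improves the angle between two of the partial derivatives, much as in Jacobi-type methods for orthogonalizing a matrix~\cite{Hes}, and $J$ measures our progress.

\begin{lemma}\label{corrugate}
Let $F$ be a smooth embedding of a grid manifold $X$, let $U=X\setminus(\partial X\cup\Gamma)$, and suppose that $J(DF)>1-\eps$ outside a compact subset of $U$. Then there is an isotopy, compactly supported in $U$, from the identity to a diffeomorphism $\psi$ with $J(D(F\circ\psi))>1-2\eps$ throughout $U$.
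\end{lemma}

\begin{proof}
Let $j$ be the infimum of $J(DF)$; we may assume $0<j\le1-2\eps$. All constants in this proof depend only on $j$ and $\eps$.

Consider a matrix $A_0$ with unit columns and $j\le J(A_0)\le1-\eps$. Two of its columns have inner product bounded away from zero. After permuting and negating coordinates we may assume $a_1\cdot a_2=b<0$. Put $n=e_1+e_2$, and for $\gamma$ in the span of $e_1$ and $e_2$ let $f_A(\gamma)=\log J(A(I+\gamma n^T))$. The effect of $\gamma$ is to add $A\gamma$ to each of the first two columns, which multiplies the numerator of $J$ by $1+n\cdot\gamma$. Expanding the two column lengths gives
\begin{align*}
f_{A_0}(\tau,\tau)&=f_{A_0}(0)-2b\tau+O(\tau^2),\\
f_{A_0}(\tau,-\tau)&=f_{A_0}(0)-2b(1-b)\tau^2+O(\tau^3).
\end{align*}
Thus the gradient $g$ of $f_A$ at $0$ is nonzero, and the second derivative $4\kappa$ in a unit direction $T$ perpendicular to $g$ is positive. This holds at $A_0$, and by compactness it holds uniformly for all $A$ within some constant distance $\rho$ of $A_0$. For these $A$ define the loop
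$$\gamma(A,s,t)=s\cos t\;T-\kappa s^2\cos2t\;g/|g|^2 ,$$
which has mean zero in $t$. By Taylor's theorem,
$$f_A(\gamma)-f_A(0)=2\kappa s^2\cos^2t-\kappa s^2\cos2t+O(s^3)=\kappa s^2+O(s^3).$$
So there are constants $\kappa_0,s_0>0$ such that, for all $t$ and all $0\le s\le s_0$,
\begin{equation}\label{gain}
J(A(I+\gamma n^T))\ge J(A)+\kappa_0s^2 .
\end{equation}

Now let $K$ be the compact set on which $J(DF)\le1-\eps$. At each point of $K$, rescale the cube coordinates so that $DF$ becomes a matrix $A_0$ with unit columns; this does not affect $J$. Choose a coordinate neighborhood of the point in which $|DF-A_0|<\rho/2$. Since $U$ has dimension at most three, we can find finitely many smooth functions $\chi_i:U\to[0,1]$, each compactly supported in one of these neighborhoods, such that some $\chi_i$ equals one at each point of $K$ and no point lies in more than four supports. For each $i$ in turn, replace the current map $F$ by $F\circ\psi_i$, where in the $i$th coordinates
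$$\psi_i(x)=x+\frac1\lambda\int_0^{\lambda\,n\cdot x}\gamma\bigl(DF(x),s\chi_i(x),t\bigr)\,dt$$
and $\lambda$ is chosen large at each step.

The integral is periodic in its upper limit. As $\lambda\to\infty$ we therefore have $\psi_i(x)=x+o(1)$ and $D\psi_i=I+\gamma n^T+o(1)$ uniformly, and the new derivative of $F$ is $DF\,(I+\gamma n^T)+o(1)$. For small $s$, the map $\psi_i$ is a local diffeomorphism of $\R^d$ equal to the identity outside a compact set, and so is a diffeomorphism. The same is true along its straight-line homotopy to the identity. Each step changes a partial derivative by $O(s)$ times its length, and at most four steps affect any point. So if $s$ is a small enough constant, $DF$ stays within $\rho$ of $A_0$ in every neighborhood and all the steps are defined.

By (\ref{gain}), with the $o(1)$ errors made small enough, these steps raise $J$ by at least $\kappa_0s^2/2$ on $K$ and leave it above $1-3\eps/2$ elsewhere. The new map satisfies the hypothesis of the lemma and still has $J\ge j$. We may therefore repeat the process with the same constants, and after finitely many rounds $J>1-2\eps$ everywhere.
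\end{proof}

\begin{lemma}\label{orthogonal}
Let $F$ be a smooth embedding of a grid manifold $X$ such that the walls of $F(X)$ meet at right angles. If $d=3$, suppose also that $F$ is $O(\delta)$-orthogonal on each wall. Then there is an isotopy of $X$, fixing $\partial X$ pointwise, from the identity to a diffeomorphism $\psi$ for which $F\circ\psi$ is $O(\delta)$-orthogonal.
\end{lemma}

\begin{proof}
Being $O(\delta)$-orthogonal is equivalent to $J\ge1-O(\delta^2)$, so by Lemma~\ref{corrugate} it is enough to achieve it near $\partial X\cup\Gamma$. For this we need only correct the derivative of $F$ along those sets.

Let $N$ be a wall or a component of $\Gamma$. Let $B_\tau$, $0\le\tau\le1$, be a smooth path of automorphisms of the tangent spaces of $X$ along $N$ that starts at the identity, fixes vectors tangent to $N$, and equals the identity near $\partial N$. Take a time-dependent vector field, supported close to $N$, that vanishes on $N\cup\partial X$ and has derivative $\dot B_\tau B_\tau^{-1}$ along $N$. Its flow fixes $N\cup\partial X$ and has derivative $B_\tau$ along $N$. Thus any such correction can be realized by an isotopy.

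Near a point where walls meet, the hypotheses already make $F$ $O(\delta)$-orthogonal. Along each wall, shear the transverse partial derivative until it is normal to the wall. Fade this correction out near the boundary of the wall; a partial shear only brings the derivative closer to the normal. Next, along $\Gamma$, shear the cross-section until its image is perpendicular to the axis, and then apply the positive symmetric map of determinant one that makes $DF$ conformal on it. (For $d=2$ only the last correction is needed.) Near the endpoints of $\Gamma$ both conditions already hold to within $O(\delta)$, so we may fade these corrections out there.
\end{proof}

\section{Mesh generation for smooth domains}

Let $\Omega$ be a smooth domain. Our method has five steps, of which the first three are purely topological.

\begin{enumerate}
\item We replace $\Omega$ by a homeomorphic {\em terraced solid} $\bigcup_i D_i\times[i,i+1]$. Here each $D_i$ is a compact planar region with smooth boundary, and $\partial D_i$ is disjoint from $\partial D_{i+1}$. Lemma~\ref{terrace} below shows that this is possible.

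\item We find one topological quadrilateral mesh in which all the curves $\partial D_i$ are straight. Perturb the curves into general position, regard them as drawn on a sphere, and add further closed curves until their union is a connected $4$-regular graph. Cover each crossing by a $2\times2$ block of squares and each arc by a $2\times4$ block, with the curves running along the midlines. In a face with $c$ corners this leaves a disk with $4c$ boundary edges. Line the disk with a ring of $4c$ squares, and fill what remains with a $1\times(2c-1)$ strip. The corners of the crossing blocks now have degree five, the corners of the strips have degree three, and all other vertices have degree four. Each curve passes straight through vertices of degree four.

\item We fill each slab $D_i\times[i,i+1]$ with one cube over each square of $D_i$. The boundary of the resulting complex is creased along the curves $\partial D_i\times\{i,i+1\}$. These creases are disjoint and straight, and each has either one or three cubes around it. We then attach a buffer layer, as in~\cite{Epp}, of one new cube on each boundary square. This adds two cubes around each crease. The result is a grid manifold $X$, homeomorphic to $\Omega$, that has no corners and whose singular curves have degree three or five.

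\item Homeomorphic smooth $3$-manifolds are diffeomorphic~\cite{Mun}, so we may choose a diffeomorphism $F:X\to\Omega$. We apply Lemma~\ref{orthogonal} to $\partial X$, extend the resulting isotopy across a collar, and then apply Lemma~\ref{orthogonal} to $X$. Now $F$ is $O(\delta)$-orthogonal.

\item We divide each cube of $X$ into $m^3$ smaller cubes, for large $m$, place their vertices using $F$, and interpolate trilinearly.
\end{enumerate}

It remains to justify the first step, and to determine the shapes of the cells near the singular curves.

\begin{lemma}\label{terrace}
Every smooth domain is homeomorphic to a terraced solid.
\end{lemma}

\begin{proof}
Write $\Omega=\{u\le0\}$, where $0$ is a regular value of $u$. After a perturbation, the height $z$ is a Morse function on $\partial\Omega$ with distinct critical values. Surround these values by disjoint closed intervals. Let $\beta(z)$ be smooth and nonzero exactly in the interiors of these intervals, with the sign of $\partial u/\partial z$ at the corresponding critical point.

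There is a vector field $V$ with $Vz=1$, vertical outside a compact set, such that $Vu$ has the sign of $\beta$ near $\partial\Omega$. Indeed, $\partial/\partial z$ serves near a critical point, at other boundary points we can add a horizontal vector to make $Vu=\beta$, and a partition of unity combines these choices. Change coordinates, preserving $z$, so that the flow lines of $V$ are vertical.

Between the intervals, the horizontal slices of $\Omega$ are now constant. Over each interval, a vertical line meets $\partial\Omega$ at most once, always crossing in the same direction. So the slice at one end of the interval lies in the interior of the slice at the other, and the part of $\partial\Omega$ between them is the graph of a continuous function. Extend this function continuously to the plane, and slide points along vertical lines, within a slightly larger interval, until its graph is horizontal. Rescaling the heights gives a terraced solid.
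\end{proof}

\begin{lemma}\label{model}
Map the vertices of the integer grid in a quadrant by $\zeta\mapsto\zeta^\alpha$ and join them by straight edges. The resulting quadrilaterals are convex. Their angles lie in $[75\dg,120\dg]$ if $\alpha=4/3$, and in $[72\dg,99\dg]$ if $\alpha=4/5$.
\end{lemma}

\begin{proof}
The image of an edge is the integral of $\alpha\zeta^{\alpha-1}$ along it. So the edge is turned through an angle $(\alpha-1)\theta$, where $\theta$ is the argument of one of its points. On the two edges at any corner of a square, other than a corner at $0$ or the corner opposite to it, the argument varies by at most $45\dg$. Such an angle therefore differs from $90\dg$ by at most $|\alpha-1|\,45\dg$. The angle at $0$ is $120\dg$ or $72\dg$. The opposite angle is
$$2\arctan\frac{\sin(\alpha\,45\dg)}{2^{\alpha/2}-\cos(\alpha\,45\dg)},$$
which is about $77.1\dg$ or $98.1\dg$ respectively.
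\end{proof}

We can now state the result of this section.

\begin{theorem}\label{smooth}
For every $\eps>0$, every smooth domain has an $\eps$-approximation whose face and dihedral angles all lie between $72\dg-\eps$ and $120\dg+\eps$, and whose scaled Jacobian is at least $\sqrt3/2-\eps$. None of the constants $72\dg$, $120\dg$, and $\sqrt3/2$ can be improved.
\end{theorem}

\begin{proof}
Fix a tube around $\Gamma$ so thin that throughout it $DF$ is, to within $O(\delta)$, conformal on cross-sections and perpendicular on the axis. In the conformal chart, the vertices of a small cube inside the tube span a right prism over a scaled copy of a quadrilateral of Lemma~\ref{model}. For the other small cubes we use the cube coordinates. In either case, as $m\to\infty$, each edge vector $e$ is mapped to $Le+o(|e|)$, where $L$ is the value of $DF$ at one vertex of the cell. So for large $m$, the edges of every cell are within angle $O(\delta)$ of those of a right prism over a convex quadrilateral with angles in $[72\dg,120\dg]$. Every face or dihedral angle of such a prism is a right angle or an angle of the base. This gives the angle bounds.

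Each partial derivative of a trilinear map is a convex combination of four of its edge vectors. In the prism, one derivative is normal to the base. The angle between the other two takes its extreme values at the corners of the base, so it lies in $[60\dg,120\dg]$. Opposite sides of the base differ in direction by at most $60\dg$, so the convex combinations inherit the $O(\delta)$ error of the edges. Hence each cell is valid, with $J\ge\sqrt3/2-O(\delta)$ throughout.

The tangent planes of the boundary faces converge to those of $\partial\Omega$. Nearest-point projection therefore gives a map $\partial X\to\partial\Omega$ that has positive Jacobian on each square, and has degree one because it is close to $F$. By the argument of Lemma~\ref{degree} it is a homeomorphism. The mesh boundary is thus a small normal graph over $\partial\Omega$, and Lemma~\ref{degree} shows that the mesh is embedded.

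For optimality, Euler's formula gives $\sum(4-\deg v)=4\chi$ for any quadrilateral mesh of a closed surface. In an $\eps$-approximation the angles around a boundary vertex total $360\dg+O(\eps)$. If $\Omega$ is a ball, some boundary vertex has degree at most three, so some face angle is at least $120\dg-O(\eps)$ and the scaled Jacobian is at most $\sqrt3/2+O(\eps)$. If $\partial\Omega$ has genus two, some boundary vertex has degree at least five, so some face angle is at most $72\dg+O(\eps)$.
\end{proof}

\section{Mesh generation for polyhedra}

A polyhedron with sharp features forces small angles, so, as in the plane, we ask only for upper bounds. The main difficulty is to close off a very fine grid at a vertex. We will cut the cells around each vertex into triangular prisms, which can be tapered to a point. These cuts propagate along columns of cells, so we arrange for all columns to run from one vertex to another without crossing. Meshes assembled from such bundles of columns also appear in the work of Lei et al.~\cite{Lei}. Let
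$$\theta^*=\arccos(-3/5)=2\arctan2\approx126.87\dg .$$
We start from any tetrahedralization, and proceed as follows.

\begin{enumerate}
\item We take the barycentric subdivision, so that the vertices can be labeled $a,b,c,d$ with each label occurring once in each tetrahedron. Around each vertex $v$ we remove a ball whose radius $R_v$ is less than a tenth of every altitude of the incident tetrahedra. Around each edge we remove a {\em spindle}: a solid of revolution, smooth except at its tips, with slope at most $\eta\le\delta$, that is a circular cone along the first and last thirds of the edge. We make all spindles similar. For small $\eta$, what remains of a tetrahedron is a topological ball whose walls meet at right angles. They are four spherical hexagons ({\em caps}), four flat hexagons, and six four-sided {\em strips} on the spindles.

\item We build a grid manifold $\Pi$ with the same pattern of walls. Five unit squares around a vertex form a pentagon with sides of length two. Glue four such pentagons, named $ac$, $ad$, $bd$, $bc$ in cyclic order, around a common corner. This gives an octagon with sides alternately of length two and four, crossed by two seams of length four. Multiply the octagon by $[0,3]$. Slit this prism from the top to depth one, along the seam separating $ac,ad$ from $bc,bd$. Slit it from the bottom to depth one along the other seam. Each slit opens into a $4\times2$ rectangle, onto which we glue a $4\times2\times1$ block of cubes.

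The two halves of the top, each extended by a side of the upper block, are the caps $a$ and $b$. The bottom similarly gives the caps $c$ and $d$. The free $4\times2$ faces of the blocks are the strips $ab$ and $cd$, and the short sides of the octagon give the other four strips. Each long side, together with an end of a block, gives a flat hexagon. The singular set consists of four vertical arcs of degree five and two horizontal arcs of degree six, at the folds of the slits. The cubes are partitioned into {\em columns} running from cap to cap: vertically in the prism, and along the direction of length two in the blocks.

\item We map a copy of $\Pi$ onto the remainder of each tetrahedron. On each strip we make position along the axis an affine function of the column coordinate, and angle around the axis an affine function of the other coordinate. These maps are exactly orthogonal. We parametrize the arcs between caps and flat hexagons at constant speed, extend over each hexagon by a diffeomorphism, and apply Lemma~\ref{orthogonal} to it. A flat hexagon gets the same map in both tetrahedra containing it. The wall maps agree where they meet, so they extend to a diffeomorphism near $\partial\Pi$. They then extend to all of $\Pi$, because every diffeomorphism of the $2$-sphere extends over the ball~\cite{Sma}. Applying Lemma~\ref{orthogonal} once more gives an $O(\delta)$-orthogonal map $F$.

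\item In very thin tubes around the singular arcs we modify $F$, by replacing the power $\zeta^{4/k}$ in the conformal chart with the map $w$ of Lemma~\ref{rhombic} below, applied in each quadrant. We use the same $w$ in every tetrahedron. The modified map is smooth and nonsingular on every closed cube of $\Pi$.

\item We divide each cube into $m^3$ smaller ones and place their vertices using the modified map. We cut each column of small cubes lengthwise, along a diagonal of its cross-section, into two chains of combinatorial triangular prisms, or {\em wedges}. Within the unit cubes touching an arc of degree five we use the diagonal specified in Lemma~\ref{rhombic}; elsewhere either will do. Each small quadrilateral on a strip has its vertices on two parallel circles, and together with their centers it spans another wedge. These wedges form chains along the spindles. Finally we join each triangle at the end of a chain to the center of the adjacent ball, forming a thin tetrahedron or {\em spike}.

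\item We cut each wedge into three hexahedra, by Y-splitting both of its triangles and joining corresponding points. We cut each spike into four hexahedra as in Lemma~\ref{spike}.
\end{enumerate}

We now supply the details of the last three steps.

\begin{lemma}\label{rhombic}
Let $\alpha=4/k$ with $k=5$ or $6$. There is a homeomorphism $w$ from the quadrant $|\arg\zeta|\le45\dg$ to the sector $|\arg w|\le\alpha\,45\dg$ that commutes with conjugation, is smooth and nonsingular even at the apex, and equals $\zeta^\alpha$ outside any prescribed neighborhood of the apex. At each point, $Dw$ takes a grid square to a figure $O(\delta)$-close to a parallelogram with angles in $[60\dg,120\dg]$. The image of the diagonal parallel to the imaginary axis cuts this parallelogram into two nonobtuse triangles.
\end{lemma}

\begin{proof}
For $\alpha\le\beta\le1$ let $L_\beta(x+iy)=x+i\lambda y$, where $\lambda=\tan(\alpha\,45\dg)/\tan(\beta\,45\dg)$. Then $1/\sqrt3\le\lambda\le1$. Define
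$$w(\rho e^{i\theta})=g(\rho)\,L_\beta(e^{i\beta\theta}).$$
Here $\beta$ is a smooth function of $\log\rho$, with derivative at most $\delta$ in absolute value, equal to $1$ for small $\rho$ and to $\alpha$ outside a small disk. The function $g$ satisfies $d\log g/d\log\rho=\beta$ and equals $\rho^\alpha$ outside that disk. The map $w$ is linear near the apex and takes the sides of the quadrant to those of the sector. Up to scaling and an error $O(\delta)$, its derivative is a rotation by $(\beta-1)\theta$ followed by $L_\beta$. It is thus a proper local diffeomorphism of degree one, and hence a homeomorphism.

The rotation is by at most $15\dg$, so it leaves the grid directions $e^{\pm i45\dg}$ on opposite sides of the positive real axis, and $L_\beta$ cannot increase the angle between them. By the distortion bound this angle remains at least $60\dg$. The $45\dg$ angles along the diagonal become at most $2\arctan(\sqrt3\tan22.5\dg)<90\dg$.
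\end{proof}

\begin{lemma}\label{wedge}
For large $m$, the triangles of every wedge have angles at most $90\dg+O(\delta)$. The three hexahedra cut from the wedge are valid, with face angles at most $120\dg+O(\delta)$ and dihedral angles at most $\theta^*+O(\delta)$.
\end{lemma}

\begin{proof}
As $m\to\infty$ the small cubes, scaled up by $m$, approach parallelepipeds from a compact family. Each of these is $O(\delta)$-close to a rectangular box or to a right prism over a parallelogram of Lemma~\ref{rhombic}. Near an arc of degree five, the columns run along the axis of this prism. Near an arc of degree six, their cross-sections are rectangular and they run along a side of the parallelogram. So in all cases the triangles have angles at most $90\dg+O(\delta)$, and the lateral edges are within $30\dg+O(\delta)$ of their normals. The Y-split depends continuously on the triangle, so the three hexahedra approach prisms over convex quadrilaterals, and are valid for large $m$.

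In a spindle, the two triangles of a wedge are isosceles, with a small apex angle, and are homothetic or translates of each other. The hexahedra are then convex frusta or prisms, with lateral edges within $O(\delta)$ of the normal.

Now consider a corner of any of these hexahedra. Its angle in the triangle is at most $120\dg$. The bound on the lateral edge makes its other two face angles, and its dihedral angles along the two edges in the triangle, at most $120\dg+O(\delta)$. The last dihedral angle $\theta$ is the projection of the angle in the triangle along the lateral edge. By the distortion bound, $\tan(\theta/2)\le\tan60\dg/\cos30\dg+O(\delta)=2+O(\delta)$.
\end{proof}

\begin{lemma}\label{spike}
Let $\Delta$ be a triangle with unit normal $\nu$ and angles at most $90\dg+O(\delta)$. Suppose that $(x-v)/R$ is within $O(\delta)$ of $\nu$ for all $x\in\Delta$. Then the tetrahedron $v\Delta$ can be cut into four valid hexahedra, with face angles at most $120\dg+O(\delta)$ and dihedral angles at most $\theta^*+O(\delta)$. The base $\Delta$ receives its Y-split, and the subdivision of each other face depends only on that face, $v$, and $R$.
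\end{lemma}

\begin{proof}
Let $\Delta$ have vertices $V_1,V_2,V_3$ and midpoints $M_{ij}$. Let $p,q,r$ be the tangents of its half-angles, so that $pq+qr+rp=1$, and put $\sigma=q+r$. We calculate as if $p,q,r\le1$; the possible excess changes our bounds on cosines by only $O(\delta)$.

We first work in the infinite prism $\Delta\times\R$, with height $h$. Let $\ell_i$ be the affine function that equals the distance from $V_i$ on both sides through $V_i$, and erect the roof $h=\min_i\ell_i/\sqrt3$. At $V_i$ the smallest function is $\ell_i$, and by the triangle inequality $\ell_i=\ell_j$ is smaller than the third function at $M_{ij}$. So the roof consists of three convex quadrilaterals, meeting at a peak above an interior point $O$. Its edges are six {\em rafters}, rising at $30\dg$ from the vertices to points above the midpoints, and three {\em ridges} from those points to the peak. There is one convex cell below the roof. Vertical partitions through the ridges form three convex cells above it.

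Place $V_1$ at the origin, $V_2$ on the positive $x$-axis, and $\Delta$ in $y\ge0$. Then $\ell_1=x+py$ and $\ell_2=|V_1V_2|-x+qy$. The first two roof faces have upward normals $(-1,-p,\sqrt3)$ and $(1,-q,\sqrt3)$, and their ridge has direction
$$e=\bigl(q-p,\;2,\;(p+q)/\sqrt3\bigr),\qquad |e|^2=\tfrac43S_q,\qquad S_q=3+p^2-pq+q^2 .$$
Since $pq\le1$, the ridge rises at no more than $30\dg$. So no angle in a vertical face exceeds $120\dg$. Let $e'$ be the corresponding vector for the ridge over $M_{13}$. The angle at $V_1$ has cosine $(1-p^2)/(1+p^2)$ and sine $2p/(1+p^2)$. From this, the horizontal parts of $e$ and $e'$ have inner product $-(3+p^2-2p\sigma)$, and $e\cdot e'=-\frac23(4+p^2-3p\sigma)$. The angles of the first roof face at $V_1$, over $M_{12}$, and at the peak therefore have cosines
$$\frac{1+3\cos\angle V_1}4,\qquad-\frac{2q-p}{2\sqrt{S_q}},\qquad-\frac{4+p^2-3p\sigma}{2\sqrt{S_qS_r}} .$$
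Each is at least $-1/2$. For the second, $S_q-(2q-p)^2=3(1-q^2+pq)\ge0$. For the third, write $S_q=3+\frac34p^2+(q-\frac p2)^2$; the Cauchy--Schwarz inequality gives
$$\sqrt{S_qS_r}\ge3+\tfrac34p^2+(q-\tfrac p2)(r-\tfrac p2)=4+p^2-\tfrac32p\sigma .$$
By symmetry, all face angles are at most $120\dg$.

The dihedral angles along the vertical edges through the $V_i$ are the angles of $\Delta$. Along a rafter at $V_1$, and along the vertical edge over $M_{12}$, the cosines are $\pm s/\sqrt{4+s^2}$ with $s=p$ or $s=q-p$, and are at least $-1/\sqrt5$. Along the ridge, the cell below has cosine $-\varphi(p,q)$ and the first cell above has cosine $-\varphi(p,p-q)$, where
$$\varphi(s,t)=\frac{2+st}{\sqrt{(4+s^2)(4+t^2)}}\le\frac{2+st}{4+st}\le\frac35\qquad\text{for }|st|\le1 .$$
For the vertical edge over $O$, put $u=p^2-2p\sigma$. Since $p\sigma\le1$ and $\sigma\ge2\tan22.5\dg>1/2$, we have $-2\le u\le0$. The horizontal parts of $e$ and $e'$ have lengths with product at least $4+(q-p)(r-p)=5+u$, so the cosine is at least $-(3+u)/(5+u)\ge-3/5$. Thus all dihedral angles are at most $\theta^*$.

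We carry the part of the prism with $h\le R/2$ onto the tetrahedron by the projective map
$$(x,h)\mapsto v+\frac{R}{2(R-h)}\,(x-v),\qquad x\in\Delta,$$
which sends the lower end of the prism to $v$. The four cells become convex cuboids, and each side face is subdivided in a way that depends only on that face, $v$, and $R$. The triangle has diameter $O(\delta R)$, so on the roof the derivative of this map is within $O(\delta)$ of half an isometry, and the angles there change by $O(\delta)$. At $v$ the face angles are $O(\delta)$, and the dihedral angles are those along the edges through the $V_i$.

Finally, we move the vertex $O$ in the base to the center $c$ of the Y-split. This turns one lateral edge by $O(\delta)$. As that edge makes angles between $60\dg-O(\delta)$ and $120\dg+O(\delta)$ with the ridges, the angles at the peak change by $O(\delta)$. All lateral edges are within $O(\delta)$ of $\nu$, so every angle at a corner in $\Delta$ is at most $120\dg+O(\delta)$.

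We must check that the three cells affected by this move are still valid. Each is swept out by the quadrilaterals $Q_\tau=(1-\tau)Q_0+\tau Q_1$, between a roof face $Q_0$ and a quadrilateral $Q_1$ of the Y-split. Its Jacobian is a convex combination of inner products of a lateral edge with the cross product of the two sides at a corner of $Q_\tau$. So it suffices that these cross products are nonzero and make angles with $\nu$ bounded below $90\dg$.

At the corner $V_i$, the two sides of $Q_0$ are the images of those of $Q_1$ under a linear map within $O(\delta)$ of $\xi\mapsto\frac12(\xi+(\nabla\ell_i\cdot\xi)\nu/\sqrt3)$. (The estimate holds on all three sides of the corner triangle, two of which meet at an angle between $60\dg$ and $90\dg+O(\delta)$.) This corner of $Q_\tau$ is therefore correctly oriented, in a plane of slope less than one.

For the other corners, the sides have bounded slope, so it is enough to bound their projected angles. The three angles at $O$ are less than $127\dg$, and so are within $14\dg$ of $120\dg$. Hence the three signed angles from $M_{ij}c$ to $M_{ij}O$ differ from one another by at most $14\dg$. They cannot all be positive or all negative, because the vectors $c-M_{ij}$ have a positive linear dependence. So each is at most $14\dg$ in absolute value. Up to $O(\delta)$, the projected angles of $Q_\tau$ then lie in $[46\dg,134\dg]$ at the midpoints and in $[92\dg,148\dg]$ at the center, as required.
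\end{proof}

Combining these lemmas gives our second main result.

\begin{theorem}\label{poly}
For every $\eps>0$, every polyhedron has a hexahedral mesh with face angles at most $120\dg+\eps$ and dihedral angles at most $\theta^*+\eps$. If the polyhedron has a tetrahedralization with $t$ elements of aspect ratio at most $A$, the mesh can be chosen to refine it and to have at most $C(A,\eps)\,t$ cells. The constant $120\dg$ cannot be improved.
\end{theorem}

\begin{proof}
For large $m$ the base of each spike is either a small triangle of bounded shape inscribed in a cap, or a triangle perpendicular to the axis of a spindle. In both cases Lemma~\ref{spike} applies with $R=R_v$. Lemmas \ref{wedge} and~\ref{spike} then give the angle bounds and the validity of every cell.

Within one tetrahedron, the wedges and spikes are straightened versions of the cells of a curved partition, and have the same orientations. Their subdivisions agree on common faces. The quadrilaterals belonging to a face of the tetrahedron lie in its plane, convex and correctly oriented, and the edges of the tetrahedron are subdivided in order. Lemma~\ref{degree}, applied first to the four faces and then to the solid, shows that the cells form a mesh of the tetrahedron. The mesh on each face depends only on choices shared by the tetrahedra on both sides, so these meshes fit together.

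To bound the complexity we reduce to finitely many shapes. Barycentric subdivision gives $24t$ tetrahedra whose aspect ratio is bounded in terms of $A$. Round every edge length to a power of a number $\mu>1$. If $\mu$ is close enough to one, depending on $A$ and $\delta$, each tetrahedron is $\delta$-close to a tetrahedron with the rounded lengths. Boundedly many tetrahedra meet at a vertex $v$, so their sizes are comparable, and we may take $R_v$ to be a power of $\mu$ within a bounded factor of these sizes. Up to scaling, there are now only finitely many rounded triangles and tetrahedra, with their labels and radii. We carry out the construction once for each, with common choices of $\eta$, $w$, and $m$, and transfer the resulting meshes to the actual tetrahedra by affine maps. This preserves validity and agreement on faces, and changes angles by $O(\delta)$. Each tetrahedron receives $O(m^3)$ cells, and $m$ depends only on $A$ and $\delta$.

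Finally, a hexahedral mesh of a polyhedron induces a quadrilateral mesh of each facet. By Theorem~\ref{planar}, every mesh of a regular hexagonal prism has a face angle of at least $120\dg$.
\end{proof}

\section{Generalizations}

Since the mesh of Theorem~\ref{poly} refines a given tetrahedralization, it can be made to respect any finite collection of internal polygons, segments, and points. Adjoining domains, or the materials within one domain, can therefore be meshed compatibly with the same angle bounds.

The proof of Theorem~\ref{smooth} applies to any grid manifold without corners, of degrees at most five, that is homeomorphic to the domain. For some topologies it gives better bounds. Suppose the domain is a shell, homeomorphic to $\Sigma\times[0,1]$ for a closed connected surface $\Sigma$. If $\Sigma$ is a torus, no singular curves are needed, so all angles can be brought within $\eps$ of $90\dg$ however the shell is shaped or knotted. If $\Sigma$ has higher genus, it can be tiled by pentagons meeting four to a vertex, and cutting each into five squares leaves only degrees four and five. Lemma~\ref{model} then gives a scaled Jacobian of $\sin72\dg-\eps$, or about $0.951$. This is optimal for every such shell, since some boundary vertex must have degree at least five.

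\section{Conclusions}

We have found the optimal angle and scaled Jacobian guarantees for hexahedral meshes of smooth domains, and the optimal bound on face angles for polyhedra. Our methods leave several questions unanswered.

\begin{itemize}
\item What is the best simultaneous bound on face and dihedral angles for polyhedra? Theorem~\ref{poly} places it between $120\dg$ and $\theta^*$.
\item Can the same bounds be attained by convex cells with flat faces?
\item Can the number of cells in Theorem~\ref{poly} be bounded in terms of $\eps$ and the number of input vertices alone?
\item How does the best scaled Jacobian for smooth domains depend on a prescribed bound for the aspect ratio of the cells?
\item Which of these guarantees survive when the boundary mesh is given and may not be subdivided?
\end{itemize}

\begin{thebibliography}{99}\small

\bibitem{BE} M.~Bern and D.~Eppstein. Quadrilateral meshing by circle packing. {\em Int. J. Comput. Geom. Appl.} 10:347--360, 2000.

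\bibitem{Bis} C.~J. Bishop. Optimal angle bounds for quadrilateral meshes. {\em Discrete Comput. Geom.} 44:308--329, 2010.

\bibitem{CT} D.~Cooper and W.~P. Thurston. Triangulating 3-manifolds using 5 vertex link types. {\em Topology} 27:23--25, 1988.

\bibitem{Epp} D.~Eppstein. Linear complexity hexahedral mesh generation. {\em Comput. Geom.} 12:3--16, 1999.

\bibitem{Eri} J.~Erickson. Efficiently hex-meshing things with topology. {\em Discrete Comput. Geom.} 52:427--449, 2014.

\bibitem{Gro} M.~Gromov. {\em Partial Differential Relations}. Springer, 1986.

\bibitem{Hes} M.~R. Hestenes. Inversion of matrices by biorthogonalization and related results. {\em J. SIAM} 6:51--90, 1958.

\bibitem{LS} F.~Labelle and J.~R. Shewchuk. Isosurface stuffing: fast tetrahedral meshes with good dihedral angles. {\em ACM Trans. Graphics} 26(3), 2007.

\bibitem{Lei} N.~Lei, X.~Zheng, J.~Jiang, Y.-Y. Lin, and D.~X. Gu. Quadrilateral and hexahedral mesh generation based on surface foliation theory. {\em Comput. Methods Appl. Mech. Engrg.} 316:758--781, 2017.

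\bibitem{Mit} S.~A. Mitchell. A characterization of the quadrilateral meshes of a surface which admit a compatible hexahedral mesh of the enclosed volume. {\em Proc. 13th STACS}, pp. 465--476, 1996.

\bibitem{MV} S.~A. Mitchell and S.~A. Vavasis. Quality mesh generation in higher dimensions. {\em SIAM J. Comput.} 29:1334--1370, 2000.

\bibitem{Mun} J.~Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. {\em Ann. of Math.} 72:521--554, 1960.

\bibitem{Nash} J.~Nash. $C^1$ isometric imbeddings. {\em Ann. of Math.} 60:383--396, 1954.

\bibitem{Pie} N.~Pietroni et al. Hex-mesh generation and processing: a survey. {\em ACM Trans. Graphics} 42(2), 2023.

\bibitem{Sma} S.~Smale. Diffeomorphisms of the 2-sphere. {\em Proc. Amer. Math. Soc.} 10:621--626, 1959.

\bibitem{The} M.~Theilli\`ere. Convex integration theory without integration. {\em Math. Z.} 300:2737--2770, 2022.

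\bibitem{Thu} W.~P. Thurston. Hexahedral decomposition of polyhedra. Posting to sci.math, 25 October 1993.

\bibitem{Tong} H.~Tong, E.~Halilaj, and Y.~J. Zhang. HybridOctree\_Hex: hybrid octree-based adaptive all-hexahedral mesh generation with Jacobian control. arXiv:2401.05984, 2024.

\bibitem{Zha} P.~Zhang. Validating hexahedra through their boundaries. arXiv:2609.19926, 2026.

\bibitem{ZCFM} P.~Zhang, J.~Chiang, X.~Fan, and K.~Mundilova. Local decomposition of hexahedral singular nodes into singular curves. arXiv:2202.09686, 2022.

\end{thebibliography}

\end{document}
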